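\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cond}[thm]{Condition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\def\qed{{\hfill $\Box$ \bigskip}}
\def\pf{\noindent{\bf Proof.} }
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\Sph{{\mathbb S}^{d-1}}
\def\EE{{\mathcal E}}
\def\FF{{\mathcal F}}
\def\QQ{{\mathcal Q}}
\def\TT{{\mathcal T}}
\def\RR{{\mathcal R}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\ud{\,\mathrm{d}}
\def\one{\mathbf{1}}
\def\HS{\mathrm{HS}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}

\title{\Large\bf The two-term Weyl law for isotropic L\'evy processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

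\begin{document}
\maketitle

\begin{abstract}
This paper proves Weyl's two-term formula for the eigenvalue counting function of an isotropic L\'evy process killed outside a bounded open set of $\R^d$, $d\ge2$. The characteristic exponent is regularly varying at infinity with index $\alpha\in(0,2]$. Nothing else is required of the process when $\alpha>1$, and it is assumed to be unimodal when $\alpha\le 1$. The formula holds on Lipschitz sets that are $C^{1,1}$ near almost every boundary point, under the usual condition that periodic billiard trajectories have measure zero. Its second coefficient depends on the process only through $\alpha$. On arbitrary bounded Lipschitz sets, we obtain the sharp order of the remainder and two-term asymptotics for Riesz means of every positive order.
\end{abstract}

\section{Introduction}\label{section:introduction}

The eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of a process killed outside a bounded open set $D\subset\R^d$ are the rates at which the modes of heat in $D$ decay, and the counting function $N_D(\lambda)=\#\{n:\lambda_n\le\lambda\}$ records them without any averaging. For Brownian motion, Weyl conjectured that the first two terms of $N_D(\lambda)$ are given by the volume $|D|$ and the surface area $|\partial D|$. For smooth $D$, the sharp order of the remainder goes back to \cite{Seeley}, and the conjecture was proved in \cite{Ivrii80} under the condition that periodic billiard trajectories have measure zero; see also \cite{DG,SV}.

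For stable processes, the first term was found in \cite{BG}. Most of what is known about the boundary term for jump processes concerns averages over the spectrum. The heat trace was studied in \cite{BK,BKS,BS,PS14}, and sums of eigenvalues of stable processes in \cite{FG}. For the spectral heat content $Q_D(t)$ of a $C^{1,1}$ open set, Kobayashi and Park \cite[Theorem 3.1]{KP} showed that $\psi^{-1}(1/t)(|D|-Q_D(t))$ converges to a multiple of $|\partial D|$ whenever the process is isotropic and its exponent $\psi$ is regularly varying with index $\alpha\in(1,2]$. The multiple depends on $\alpha$ alone. Extensions were given in \cite{LP,Sarkar}. Statements of this kind do not imply a second term for $N_D(\lambda)$. Precise eigenvalue asymptotics are known for intervals \cite{KKM,Kw}. In higher dimensions, the closest result is that of Ivrii \cite{Ivrii16}, who obtained the two-term law for fractional powers of the Laplacian on smooth sets under the non-periodicity condition; see \cite[Section 1.5]{Zhang} for a recent account.

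Theorem \ref{thm:main} shows that the universality found in \cite{KP} is already present in the eigenvalues. Under the non-periodicity condition, and for every process considered there,
\[
N_D(\lambda)=W_d|D|\,\psi^{-1}(\lambda)^d-c_\alpha|\partial D|\,\psi^{-1}(\lambda)^{d-1}+o\big(\psi^{-1}(\lambda)^{d-1}\big).
\]

The theorem goes beyond the earlier work in three respects. First, for $\alpha>1$ the L\'evy measure may be singular, and $\psi$ need be neither homogeneous nor smooth. Second, for unimodal processes it covers all $\alpha\in(0,2]$, including the threshold $\alpha=1$ set aside in \cite{KP}. Third, the boundary may have edges and corners, and the remainder bound $O(\psi^{-1}(\lambda)^{d-1})$ holds on every bounded Lipschitz set. To our knowledge, the last two statements are new even for the fractional Laplacian. We do not remove the non-periodicity condition.

Here is the plan of the proof. A jump process has no wave equation with finite speed of propagation, and we construct no boundary parametrix. We dilate $D$ by $k=\psi^{-1}(\lambda)$, as in \cite{KP}, and integrate the spectral function over three zones. At bounded distance from the boundary, it converges to the spectral function of a stable process in a half-space (Lemma \ref{lemma:layer}). At intermediate distances, we decompose it into wave packets and follow each packet in the one direction of time in which it stays inside the set longer (Lemmas \ref{lemma:packet} and \ref{lemma:middle}). The remark that one direction suffices goes back to \cite{Seeley}. At distances of order $k$, we need to know that waves are reflected like billiard balls. For this we use semiclassical measures, as \cite{GL} does for the Laplacian. The reflection law itself is deduced from the fact that sliding a function along the boundary barely changes its nonlocal energy (Lemmas \ref{lemma:deform} and \ref{lemma:propagation}). Non-periodicity then enters as in \cite{DG,Ivrii80} (Lemma \ref{lemma:inside}).

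Section \ref{section:preliminaries} collects definitions and tools, Section \ref{section:main} contains the results and their proofs, and Section \ref{section:examples} gives examples. The letters $c$ and $C$ denote positive constants that do not depend on the large parameter $k$. Inner products are linear in the first variable, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm.

\section{Preliminaries}\label{section:preliminaries}

Let $X$ be an isotropic L\'evy process in $\R^d$, $d\ge2$, with characteristic exponent
\[
\psi(\xi)=a|\xi|^2+\int_{\R^d}(1-\cos\xi\cdot z)\,\nu(\mathrm dz).
\]
We also regard $\psi$ as a function of $|\xi|$, and we set $\psi^{-1}(\lambda)=\inf\{s>0:\psi(s)\ge\lambda\}$. We write $\psi\in\RR_\alpha(\infty)$ if $\psi(ks)/\psi(k)\to s^\alpha$ as $k\to\infty$ for all $s>0$. The process is \emph{unimodal} if $\nu$ has a radially non-increasing density. Every subordinate Brownian motion is unimodal. The following is assumed throughout.

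\begin{cond}\label{cond}
$\psi\in\RR_\alpha(\infty)$, and either {\rm(A)} $\alpha\in(1,2]$, or {\rm(B)} $\alpha\in(0,1]$ and $X$ is unimodal.
\end{cond}

Then $X$ has a bounded continuous density $p(t,x)$. In case (B) we have $a=0$, and $p(t,\cdot)$ is radially non-increasing by \cite{Watanabe}, so that $p(t,x)\le C|x|^{-d}$. If $\tau_U$ is the exit time from an open set $U$, the killed process has density
\begin{equation}\label{eqn:Hunt}
p_U(t,x,y)=p(t,y-x)-\E_x\big[p(t-\tau_U,y-X_{\tau_U});\,\tau_U<t\big].
\end{equation}
Its Dirichlet form is
\[
\EE(u)=(2\pi)^{-d}\int\psi|\widehat u|^2\ud\xi=a\|\nabla u\|^2+\frac12\int\|\nabla_zu\|^2\,\nu(\mathrm dz),\qquad \nabla_zu=u(\cdot+z)-u.
\]
The domain $\FF(U)$ is the closure of $C_c^\infty(U)$ with respect to $\EE_1(u)=\EE(u)+\|u\|^2$. For bounded $D$, the numbers $\lambda_n$ are the eigenvalues of the non-negative self-adjoint operator associated with $(\EE,\FF(D))$. We will use the standard estimates (see \cite{Pruitt})
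\begin{equation}\label{eqn:Pruitt}
\P_0\Big(\sup_{s\le t}|X_s|\ge r\Big)\le Ct\,h(r),\qquad h(r):=\frac a{r^2}+\int\Big(\frac{|z|^2}{r^2}\wedge1\Big)\nu(\mathrm dz)\le C\sup_{s\le1/r}\psi(s),
\end{equation}
in which $C$ depends only on $d$.

The scaled process $\{kX_{t/\psi(k)}\}_{t\ge0}$ has exponent $\psi_k(\xi)=\psi(k\xi)/\psi(k)$. Let $a_k$ and $\nu_k$ be its Gaussian coefficient and its L\'evy measure. Fix $\beta\in(1,\alpha)$ in case (A), and let $\beta=3/2$ in case (B).

\begin{lemma}\label{lemma:symbol}
In case {\rm(A)}, suppose that $\nu$ has bounded support. For large $k$,
\begin{equation}\label{eqn:growth}
c|\xi|^{\alpha/2}-1\le\psi_k(\xi)\le C(1+|\xi|^2),
\end{equation}
and the derivatives $\psi_k'$ are H\"older continuous of order $\beta-1$ on $[1/4,4]$, uniformly in $k$. As $k\to\infty$, $\psi_k(s)\to s^\alpha$ locally uniformly on $[0,\infty)$ and in $C^1[1/4,4]$. Moreover,
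\begin{equation}\label{eqn:moment}
a_k+\int(|z|^2\wedge|z|^\beta)\,\nu_k(\mathrm dz)\le C\ \text{ in case {\rm(A)}},\qquad s|\psi_k'(s)|\le C\psi_k(s)\ \text{ for $s>0$ in case {\rm(B)}}.
\end{equation}
\end{lemma}
\pf
The locally uniform convergence and the lower bound follow from \cite[Theorems 1.5.2 and 1.5.6]{BGT}. The upper bound follows from the subadditivity of $\sqrt{\psi_k}$.

In case (A), take $\beta'\in(\beta,\alpha)$. By \eqref{eqn:Pruitt} and Potter's bound, $a_k+\int(|z|^2\wedge1)\nu_k(\mathrm dz)\le C$ and $\nu_k(|z|>r)\le Cr^{-\beta'}$ for $r\ge 1$; here we use that $\nu_k$ is supported in a ball of radius $Ck$. This proves \eqref{eqn:moment}. The H\"older bound follows from $\nabla\psi_k(\xi)=2a_k\xi+\int z\sin(\xi\cdot z)\nu_k(\mathrm dz)$.

In case (B), $\nu_k$ is a mixture of uniform distributions on centered balls. Thus $\psi_k(s)=\int(1-m(rs))M_k(\mathrm dr)$, where $m$ is the Fourier transform of the uniform distribution on the unit ball. Standard Bessel function estimates give
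\[
1-m(s)\asymp s^2\wedge1,\qquad |m'(s)|\le C(s\wedge s^{-3/2}),\qquad |m''(s)|\le C(1\wedge s^{-3/2}).
\]
These imply \eqref{eqn:moment} and $\int(r^2\wedge1)M_k(\mathrm dr)\le C\psi_k(1)=C$. They also show that the $C^{1,1/2}[1/4,4]$ norm of $s\mapsto 1-m(rs)$ is at most $C(r^2\wedge1)$, which gives the H\"older bound. In both cases, the convergence in $C^1$ follows from the Arzel\`a--Ascoli theorem.
\qed

Next we recall the billiard flow. Let $D$ be a bounded Lipschitz open set. We call $z\in\partial D$ a \emph{$C^{1,1}$ point} if, near $z$ and in some orthonormal coordinates, $D$ is the region above the graph of a $C^{1,1}$ function. Suppose that almost every point of $\partial D$ is a $C^{1,1}$ point. The trajectory $\Phi^t(x,\omega)$ of $(x,\omega)\in D\times\Sph$ moves along straight lines at unit speed and is reflected specularly at $\partial D$. We call it \emph{regular} on a bounded time interval if it has finitely many reflections there, all at $C^{1,1}$ points, and none of them tangential or perpendicular.

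Almost every trajectory is regular on every bounded interval. Indeed, by the area formula, almost every line meets $\partial D$ only at $C^{1,1}$ points and neither tangentially nor perpendicularly. The map from one reflection to the next preserves the finite measure $|\omega\cdot\mathbf n|\ud S\ud\omega$, where $\mathbf n$ is the unit normal and $\mathrm dS$ is surface measure. Poincar\'e recurrence then rules out an accumulation of reflections. We say that $D$ is \emph{non-periodic} if the points $(x,\omega)$ with periodic trajectories form a null set.

We need two more tools. The first is a local form of Esseen's smoothing inequality. Let $\mu$ and $\mu_0$ be finite measures on $\R$ of equal mass, and let $Z(t)=\int e^{-ity}(\mu-\mu_0)(\mathrm dy)$. Then, for all $T>0$ and $\Lambda\in\R$,
\begin{equation}\label{eqn:Esseen}
\big|(\mu-\mu_0)(-\infty,\Lambda]\big|\le C\int_{-T}^T\frac{|Z(t)|}{|t|}\ud t+C\int\frac{\mu_0(\mathrm dy)}{1+T^2(y-\Lambda)^2}.
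\end{equation}
To see this, we may take $T=1$ and $\Lambda=0$. Let $g$ be a Schwartz probability density with $\widehat g$ supported in $[-1,1]$. Put $G_1(y)=\int_y^\infty g$ and $G_2=g*(1+y^2)^{-1}$. Then $G_2(y)\asymp(1+y^2)^{-1}$ and $|\one_{(-\infty,0]}-G_1|\le CG_2$. So the left side is at most $|(\mu-\mu_0)(G_1)|+C|(\mu-\mu_0)(G_2)|+2C\mu_0(G_2)$, and Fourier inversion bounds the first two terms.

The second tool is the \emph{superposition principle} \cite[Theorem 8.2.1]{AGS}. Let $V$ be a bounded Borel vector field on $\R^n$. Let $\gamma_t$, for $t$ in a compact interval, be a weakly continuous family of probability measures solving $\partial_t\gamma_t+\operatorname{div}(V\gamma_t)=0$. Then $\gamma_t$ is the law of $y(t)$ for a random absolutely continuous curve satisfying $y'(t)=V(y(t))$ for almost every $t$.

Finally, let $W_d=(2\pi)^{-d}|B(0,1)|$ and $\HH=\{x\in\R^d:x_d>0\}$. With $p^{(\alpha)}$ denoting the density for the exponent $|\xi|^\alpha$, define
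\begin{equation}\label{eqn:constant}
B_\alpha=\int_0^\infty\Big(p^{(\alpha)}(1,0)-p^{(\alpha)}_\HH(1,se_d,se_d)\Big)\ud s,\qquad c_\alpha=\frac{B_\alpha}{\Gamma(1+(d-1)/\alpha)}.
\end{equation}
The number $B_\alpha\in(0,\infty)$ is the second heat trace coefficient of \cite{BK}. For $\alpha=2$, the reflection principle gives Weyl's value $c_2=W_{d-1}/4$.

\section{Main Results}\label{section:main}

We can now state the theorem.

\begin{thm}\label{thm:main}
Let $D$ be a bounded Lipschitz open set in $\R^d$ with $d\ge2$, and let $X$ be an isotropic L\'evy process satisfying Condition \ref{cond}. Then the following hold as $\lambda\to\infty$.
\begin{enumerate}[\rm(i)]
\item $N_D(\lambda)=W_d|D|\,\psi^{-1}(\lambda)^d+O\big(\psi^{-1}(\lambda)^{d-1}\big)$.
\item If almost every point of $\partial D$ is a $C^{1,1}$ point and $D$ is non-periodic, then
\[
N_D(\lambda)=W_d|D|\,\psi^{-1}(\lambda)^d-c_\alpha|\partial D|\,\psi^{-1}(\lambda)^{d-1}+o\big(\psi^{-1}(\lambda)^{d-1}\big).
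\]
\end{enumerate}
\end{thm}

Part (ii) locates the individual eigenvalues.

\begin{corollary}\label{cor:eigen}
Under the assumptions of Theorem \ref{thm:main}{\rm(ii)},
\[
\psi^{-1}(\lambda_n)=\Big(\frac n{W_d|D|}\Big)^{1/d}+\frac{c_\alpha|\partial D|}{d\,W_d|D|}+o(1)\quad\text{as }n\to\infty.
\]
\end{corollary}
\pf
The function $\psi^{-1}$ is left-continuous, so $N_D(\lambda-)$ has the same expansion as $N_D(\lambda)$. Insert it in $N_D(\lambda_n-)<n\le N_D(\lambda_n)$ and take $d$th roots.
\qed

After a small amount of averaging, no assumption beyond the Lipschitz condition is needed. For the Laplacian, the next statement is due to \cite{FL}. For stable processes, $\gamma=1$ and smoother sets, it is due to \cite{FG}. Its proof closes this section.

\begin{corollary}\label{cor:Riesz}
Under the assumptions of Theorem \ref{thm:main}{\rm(i)}, for every $\gamma>0$,
\[
\sum_n\Big(1-\frac{\lambda_n}\lambda\Big)_+^\gamma=\frac{|D|}{(2\pi)^d}\int\Big(1-\frac{\psi(\xi)}\lambda\Big)_+^\gamma\ud\xi-\Big(\frac{\Gamma(\gamma+1)B_\alpha|\partial D|}{\Gamma(\gamma+1+\frac{d-1}\alpha)}+o(1)\Big)\psi^{-1}(\lambda)^{d-1}.
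\]
\end{corollary}

We begin the proof of the theorem with a reduction in case (A). Let $v=\nu(|z|>\operatorname{diam}D)$, and let $\widetilde\psi$ be the exponent obtained by deleting the jumps longer than $\operatorname{diam}D$. The deletion lowers every eigenvalue by exactly $v$, and $0\le\psi-\widetilde\psi\le2v$. By Lemma \ref{lemma:symbol}, $\widetilde\psi'(s)\sim\alpha\psi(s)/s\to\infty$. Hence $\psi^{-1}(\lambda)=\widetilde\psi^{-1}(\lambda-v)+o(1)$, and $\{\psi\le\lambda\}$ lies between two balls whose radii have this same form. We may therefore assume in case (A) that $\nu$ has bounded support.

Until the end of this section we work on $U=kD$ with $k$ large, and $\delta(x)=\operatorname{dist}(x,U^c)$. The symbols $X$, $\EE$, $\FF$ and $p$ now refer to the exponent $\psi_k$. Let $H$ be the operator of $(\EE,\FF(U))$ and let $H_0=\psi_k(-i\nabla)$. Functions of $H$ are extended by zero on $L^2(U^c)$. Note that
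\begin{equation}\label{eqn:restrict}
Hf=\one_UH_0f\quad\text{for }f\in C_c^\infty(U).
\end{equation}
Let $\Lambda=\Lambda_k$ be any energy levels tending to $1$, and define $s_\Lambda\to1$ by $\psi_k(s_\Lambda)=\Lambda$. Put
\[
P=\one_{[0,\Lambda]}(H),\qquad P_0=\one_{[0,\Lambda]}(H_0),\qquad e(x)=P(x,x)-W_ds_\Lambda^d\quad(x\in U).
\]
Since $P(x,x)\le\exp(\Lambda)p(1,0)$, we have $|e|\le C$. When $\Lambda=1$,
\begin{equation}\label{eqn:goal}
N_D(\psi(k))-W_d|D|k^d=\int_Ue(x)\ud x.
\end{equation}
We will often use the bound $|\{x\in U:\delta(x)\le r\}|\le Ck^{d-1}r$.

A \emph{cutoff of size $\rho\ge1$ centered at $x_0$} is a real function $\chi\in C_c^\infty(B(x_0,\rho))$ such that $B(x_0,2\rho)\subset U$ and $|\nabla^j\chi|\le C\rho^{-j}$ for $j=0,1,2$. The first lemma compares the killed and free semigroups on the support of a cutoff.

\begin{lemma}\label{lemma:HS}
For each $t>0$, we have $0\le p(t,0)-p_U(t,x,x)\le C_t(1+\delta(x))^{-\beta}$. If $\chi$ is a cutoff of size $\rho$, then
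\[
\|e^{-H}\chi-\chi e^{-H_0}\|_\HS^2+\|e^{-H_0}\chi-\chi e^{-H_0}\|_\HS^2\le C\rho^{d-\beta}.
\]
\end{lemma}
\pf
By the semigroup property,
\begin{equation}\label{eqn:square}
p(2t,0)-p_U(2t,x,x)=\int\big(p(t,y-x)^2-p_U(t,x,y)^2\big)\ud y.
\end{equation}
This is at most $2p(t,0)\P_x(\tau_U\le t)$. In case (A), \eqref{eqn:Pruitt} and \eqref{eqn:moment} give $\P_0(\sup_{s\le t}|X_s|\ge r)\le Ctr^{-\beta}$ for $r\ge1$, which proves the first claim. In case (B), it follows from \eqref{eqn:Hunt} and $p(t,x)\le C|x|^{-d}$. Since $(p-p_U)^2\le p^2-p_U^2$, we deduce from \eqref{eqn:square} that $\|(e^{-H_0}-e^{-H})\chi\|_\HS^2\le C\rho^{d-\beta}$. Finally,
\[
\|e^{-H_0}\chi-\chi e^{-H_0}\|_\HS^2=\int p(1,z)^2\|\nabla_z\chi\|^2\ud z\le C\rho^d\int p(1,z)^2\Big(\frac{|z|^2}{\rho^2}\wedge1\Big)\ud z\le C\rho^{d-\beta}.
\]
The last step uses $p(1,\cdot)\le C$, together with the tail bound in case (A) and the pointwise bound in case (B).
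\qed

For a cutoff $\chi$, consider the wave packets $\varphi_\xi(x)=\chi(x)e^{i\xi\cdot x}$, and set $\Delta(\xi)=\la(P-P_0)\varphi_\xi,\varphi_\xi\ra$. Plancherel's theorem gives
\begin{equation}\label{eqn:resolution}
\int\chi^2e\ud x=(2\pi)^{-d}\int\Delta(\xi)\ud\xi.
\end{equation}
We say that $\ell>0$ is a \emph{free length} in the direction $\omega\in\Sph$ if, for one of the two choices of sign, $B(x_0\pm t\omega,\rho)\subset U$ for all $t\in[0,\ell]$. The next lemma shows that packets with a long free length contribute little.

\begin{lemma}\label{lemma:packet}
Let $\chi$ be a cutoff of size $\rho$, let $0<w\le1/4$, and let $\ell$ be a free length in the direction $\omega$. Then
\begin{align}
\int_{||\xi|-s_\Lambda|>w}|\Delta(\xi)|\ud\xi&\le C\rho^d\big(\rho^{-2}w^{-1}+\rho^{-\beta}\big),\label{eqn:off}\\
\int_{|s-s_\Lambda|\le w}|\Delta(s\omega)|\ud s&\le C\rho^d\big(\ell^{-1}+w\ell\rho^{-\beta}+w\rho^{-2}\big).\label{eqn:on}
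\end{align}
\end{lemma}
\pf
Let $1/2\le|\xi|\le2$ and $v=\nabla\psi_k(\xi)$. By Lemma \ref{lemma:symbol},
\begin{equation}\label{eqn:Taylor}
|\psi_k(\xi+\zeta)-\psi_k(\xi)-v\cdot\zeta|\le C(|\zeta|^\beta+|\zeta|^2)\quad\text{for all }\zeta\in\R^d.
\end{equation}
Also $\int|\zeta|^{2j}|\widehat\chi|^2\le C\rho^{d-2j}$ for real $j\in[0,2]$. Hence, by \eqref{eqn:restrict},
\begin{equation}\label{eqn:quasimode}
\|(H-\psi_k(\xi))\varphi_\xi\|^2\le\|(H_0-\psi_k(\xi))\varphi_\xi\|^2\le C\rho^{d-2}.
\end{equation}
By Chebyshev's inequality for spectral measures, both $\la P\varphi_\xi,\varphi_\xi\ra$ and $\la P_0\varphi_\xi,\varphi_\xi\ra$ differ from $\one_{\{|\xi|\le s_\Lambda\}}\|\chi\|^2$ by at most $C\rho^{d-2}(|\xi|-s_\Lambda)^{-2}$. This accounts for the first term of \eqref{eqn:off}. For $|\xi|\notin[1/2,2]$ we have $|\psi_k(\xi)-\Lambda|\ge c$, and the same argument applied to the semigroups gives
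\[
|\Delta(\xi)|\le C\|(e^{-H}-e^{-\psi_k(\xi)})\varphi_\xi\|^2+C\|(e^{-H_0}-e^{-\psi_k(\xi)})\varphi_\xi\|^2.
\]
The integral of the right side over $\xi\in\R^d$ is a constant times the quantity estimated in Lemma \ref{lemma:HS}. This proves \eqref{eqn:off}.

Now let $\xi=s\omega$ with $|s-s_\Lambda|\le w$. Then $v$ is a positive multiple of $\omega$ and $|v|\le3$. Define
\[
f_t(x)=e^{-it\psi_k(\xi)}e^{i\xi\cdot x}\chi(x-tv).
\]
By \eqref{eqn:Taylor}, $\|i\partial_tf_t-H_0f_t\|\le C\rho^{d/2-\beta}$, so Duhamel's formula yields
\begin{equation}\label{eqn:free}
\|e^{-itH_0}\varphi_\xi-f_t\|\le C|t|\rho^{d/2-\beta}\quad\text{for all }t\in\R.
\end{equation}
For all $t$ of one sign with $|t|\le\ell/3$, we have $f_t\in C_c^\infty(U)$. For these $t$, \eqref{eqn:restrict} shows that \eqref{eqn:free} also holds with $H$ in place of $H_0$. The function $Z_\xi(t)=\la(e^{-itH}-e^{-itH_0})\varphi_\xi,\varphi_\xi\ra$ satisfies $Z_\xi(-t)=\overline{Z_\xi(t)}$. Therefore, for both signs of $t$,
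\begin{equation}\label{eqn:Z}
|Z_\xi(t)|\le C|t|\rho^{d-\beta},\qquad|t|\le\ell/3.
\end{equation}
When $|\zeta|\le1/4$, the function $s\mapsto\psi_k(s\omega+\zeta)$ has derivative at least $c$ on $|s-s_\Lambda|\le w$. Since $\int_{|\zeta|>1/4}|\widehat\chi|^2\le C\rho^{d-2}$, it follows that, for every $T>0$,
\begin{equation}\label{eqn:Lorentz}
\int_{|s-s_\Lambda|\le w}\big\la(1+T^2(H_0-\Lambda)^2)^{-1}\varphi_{s\omega},\varphi_{s\omega}\big\ra\ud s\le C\rho^d(T^{-1}+w\rho^{-2}).
\end{equation}
Apply \eqref{eqn:Esseen} with $T=\ell/3$ to the spectral measures of $\varphi_{s\omega}$ for $H$ and $H_0$, and integrate in $s$. Then \eqref{eqn:Z} and \eqref{eqn:Lorentz} give \eqref{eqn:on}.
\qed

We now introduce the functions that separate the three zones. Fix a smooth function $\vartheta:\R\to[0,\pi/2]$ that equals $0$ on $(-\infty,5/4]$ and $\pi/2$ on $[7/4,\infty)$. For $r\ge1$, let $\delta^{(r)}$ be the convolution of $\delta$ with a standard radial mollifier of radius $r/4$, and put
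\[
\sigma_r=\sin\vartheta(\delta^{(r)}/r),\qquad\kappa_r=\cos\vartheta(\delta^{(r)}/r).
\]
Then $\sigma_r=0$ where $\delta\le r$, and $\sigma_r=1$ where $\delta\ge2r$. The derivatives of order $j$ of both functions are $O(r^{-j})$. Moreover $\sigma_r^2-\sigma_{2r}^2=(\sigma_r\kappa_{2r})^2$. Let $\theta=(\beta-1)/7$.

\begin{lemma}\label{lemma:middle}
There is a bounded function $\eta$ on $(0,\infty)$ with $\eta(0+)=0$ such that, whenever $R\ge1$, $n\ge0$ is an integer and $2^nR\le\eps k$,
\[
\Big|\int_U(\sigma_R^2-\sigma_{2^nR}^2)\,e\ud x\Big|\le k^{d-1}\big(CR^{-\theta}+\eta(\eps)\big).
\]
\end{lemma}
\pf
Let $\delta_D(x)=\operatorname{dist}(x,D^c)$. For $x\in D$, let $L(x,\omega)$ be the length of the component of $D\cap(x+\R\omega)$ containing $x$. The integral of $1/L$ along a line counts these components. So the area formula gives
\begin{equation}\label{eqn:chords}
\int_D\frac{\mathrm dx}{L(x,\omega)}\le|\partial D|\quad\text{for every }\omega\in\Sph.
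\end{equation}
We claim that, for $1\le r\le k\operatorname{diam}D$,
\begin{equation}\label{eqn:shell}
\Big|\int_U(\sigma_r\kappa_{2r})^2e\ud x\Big|\le Ck^{d-1}\Big(r^{-\theta}+\frac rk+\int_{\Sph}\int_{\{r/2\le k\delta_D\le5r\}}\frac{\mathrm dx\ud\omega}{L(x,\omega)}\Big).
\end{equation}
The left side vanishes for larger $r$. The lemma follows by summing over $r=R,2R,\ldots,2^{n-1}R$, because the shells have bounded overlap and, by \eqref{eqn:chords}, the integral of $1/L$ over $\{0<\delta_D\le5\eps\}\times\Sph$ tends to $0$ with $\eps$.

For bounded $r$, \eqref{eqn:shell} follows from $|e|\le C$. So let $r$ be large, and set $\rho=r^{1-\theta}$ and $w=r^{-1+3\theta}$. Fix a real $\chi_*\in C_c^\infty(B(0,1))$ with $\sum_j\chi_*(x-j)^2=1$, where $j$ ranges over $d^{-1/2}\mathbb Z^d$. Put $x_j=\rho j$ and
\[
\chi_j(x)=\sigma_r(x)\kappa_{2r}(x)\chi_*((x-x_j)/\rho),
\]
keeping only the non-zero functions. They are cutoffs of size $\rho$, with $7r/8\le\delta(x_j)\le33r/8$ and $\sum_j\rho^d\le Ck^{d-1}r$. Let $\ell_j(\omega)$ be the largest free length for $\chi_j$ in the direction $\omega$ that does not exceed $r^{1+\theta}$. Clearly $\ell_j(\omega)\ge r/2$. By \eqref{eqn:resolution} and Lemma \ref{lemma:packet}, the left side of \eqref{eqn:shell} is at most
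\begin{equation}\label{eqn:sum}
Ck^{d-1}\big(r^{-\theta}+r^{1-\beta+(\beta+4)\theta}\big)+C\int_{\Sph}\sum_j\frac{\rho^d}{\ell_j(\omega)}\ud\omega.
\end{equation}
The choice of $\theta$ ensures that $1-\beta+(\beta+4)\theta\le-\theta$.

It remains to compare $\ell_j$ with $L$. As $D$ is Lipschitz, there are $\eps_0,c_0\in(0,1)$ and a finite set of unit vectors with the following property. If $\delta(x_j)\le\eps_0k$, then one of these vectors, $\mathbf e$, satisfies
\[
B(y+s\mathbf e,c_0s)\subset U\quad\text{for all }y\in U\cap B(x_j,\eps_0k)\text{ and }0<s\le\eps_0k.
\]
If $5r>\eps_0k$, then $\ell_j\ge ck$ and \eqref{eqn:shell} follows. Otherwise, take $s=2\rho/c_0$, which is at most $r/8$. For $x\in B(x_j,\rho)$, the point $y=x-s\mathbf e$ satisfies $r/2\le\delta(y)\le5r$. For one choice of sign, $y\pm t\omega\in U$ for $0\le t<kL(y/k,\omega)/2$. If in addition $t\le\eps_0k/2$, then
\[
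B(x_j\pm t\omega,\rho)\subset B(y\pm t\omega+s\mathbf e,2\rho)\subset U.
\]
Consequently,
\[
\frac1{\ell_j(\omega)}\le\frac1{r^{1+\theta}}+\frac2{\eps_0k}+\frac2{kL((x-s\mathbf e)/k,\omega)}\quad\text{for all }x\in B(x_j,\rho).
\]
Integrate over $B(x_j,\rho)$ and sum over $j$. The balls have bounded overlap and $\mathbf e$ takes finitely many values, so \eqref{eqn:sum} gives \eqref{eqn:shell}.
\qed

This is enough for the first half of the theorem.\bigskip

\noindent\textbf{Derivation of the remainder bound in Theorem \ref{thm:main}.}
Take $k=\psi^{-1}(\lambda)$ and $\Lambda=1$. We have $|\int_U\kappa_1^2e|\le Ck^{d-1}$ because $|e|\le C$. Lemma \ref{lemma:middle}, with $R=1$ and $n$ so large that $\sigma_{2^n}=0$, gives $|\int_U\sigma_1^2e|\le Ck^{d-1}$. Now (i) follows from \eqref{eqn:goal}.
\qed

The second term comes from the boundary layer. Let $H_\HH$ be the operator of the $\alpha$-stable process killed outside $\HH$. By translation invariance, the bounded function $\one_{[0,1]}(H_\HH)(x,x)-W_d$ depends only on $x_d$. We denote it by $e_\HH(x_d)$ and set
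\[
I(R)=\int_0^\infty\cos^2\vartheta(s/R)\,e_\HH(s)\ud s,\qquad R>0.
\]

\begin{lemma}\label{lemma:layer}
For every $R\ge1$, we have $\lim_{k\to\infty}k^{1-d}\int_U\kappa_R^2e\ud x=|\partial D|\,I(R)$.
\end{lemma}
\pf
For almost every $z\in\partial D$, after a rotation, the sets $U_k=k(D-z)$ converge to $\HH$ in the following sense. Each compact subset of $\HH$ eventually lies in $U_k$, each compact subset of $\{x_d<0\}$ eventually misses $U_k$, and the surface measure of $\partial U_k$ converges vaguely to that of $\partial\HH$. Fix such a point $z$.

Since $\psi_k\to|\cdot|^\alpha$, the scaled processes converge weakly to the stable process in the Skorokhod space \cite[Theorem 15.17]{Kallenberg}. For each $t>0$ and almost every $y\in\HH$, the infimum over $[0,t]$ of the last coordinate of the stable process started at $y$ is almost surely non-zero. For such $y$ and bounded continuous $f$, it follows that $\E_y[f(X_t);\tau_{U_k}>t]$ converges to its analogue for the stable process in $\HH$. Also $p(s,\cdot)\to p^{(\alpha)}(s,\cdot)$ uniformly and in $L^1$, by \eqref{eqn:growth}, Fourier inversion and Scheff\'e's lemma. For $x\in\HH$, $s<t/4$ and large $k$, the semigroup property and \eqref{eqn:Pruitt} give
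\[
\Big|p_{U_k}(t,x,x)-\int p(s,y-x)\,\E_y\big[p(s,X_{t-2s}-x);\tau_{U_k}>t-2s\big]\ud y\Big|\le C_t\P_x(\tau_{U_k}\le s)\le C_{t,x}\,s.
\]
Letting $k\to\infty$ and then $s\to0$, we obtain
\begin{equation}\label{eqn:kernel}
p_{U_k}(t,x,x)\to p_\HH^{(\alpha)}(t,x,x)\quad\text{for }t>0\text{ and }x_d\ne0.
\end{equation}

Let $0\le f\in C_c(\R^d)$. By \eqref{eqn:kernel} and the continuity theorem for Laplace transforms, the measures $J\mapsto\int f(x-kz)\one_J(H)(x,x)\ud x$ converge vaguely to the corresponding measure for $H_\HH$. The limit has no atom at $1$. Indeed, if $1$ were an eigenvalue of $H_\HH$, then by scaling so would be every positive number, which is impossible in a separable Hilbert space. Since $\Lambda_k\to1$, we conclude that
\begin{equation}\label{eqn:weakstar}
\one_{U_k}(x)\,e(kz+x)\to\one_\HH(x)\,e_\HH(x_d)\quad\text{weakly-$*$ in }L^\infty(\R^d).
\end{equation}

To sum these local limits, take a radial function $0\le g\in C_c(\R^d)$ with $g\ge1$ on $B(0,3R)$. Let $G(x)=\int_{\partial U}g(x-y)\ud S(y)$, and note that $G\ge c$ on $U\cap\{\delta\le2R\}$. By Fubini's theorem,
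\[
k^{1-d}\int_U\kappa_R^2e\ud x=\int_{\partial D}\int_{k(D-z)}\frac{\kappa_R(kz+x)^2\,e(kz+x)}{G(kz+x)}\,g(x)\ud x\ud S(z).
\]
For almost every $z$, we have $\kappa_R(kz+x)\to\cos\vartheta(x_d/R)$ and $G(kz+x)\to\int_{\R^{d-1}}g(\tilde y,x_d)\ud\tilde y$. By \eqref{eqn:weakstar}, the inner integral then tends to $I(R)$. It is bounded uniformly in $z$ and $k$, and the lemma follows.
\qed

Lemmas \ref{lemma:middle} and \ref{lemma:layer} imply that narrow spectral windows do not concentrate at the boundary. Namely, for fixed $b>0$, the projection $\Pi_b=\one_{(1-b/k,\,1+b/k]}(H)$ satisfies
\begin{equation}\label{eqn:nonconcentration}
\lim_{\eps\to0}\limsup_{k\to\infty}k^{1-d}\|\one_{\{\delta\le\eps k\}}\Pi_b\|_\HS^2=0.
\end{equation}
Indeed, let $e_\pm$ be the function $e$ for $\Lambda=1\pm b/k$, and choose $r=2^nR\in[\eps k,2\eps k)$. The squared norm is at most $\int_U\kappa_r^2(e_+-e_-)+Cb\eps k^{d-1}$. Since $\kappa_r^2=\kappa_R^2+\sigma_R^2-\sigma_r^2$, the upper limit in $k$ is at most $CR^{-\theta}+2\eta(2\eps)+Cb\eps$, and $R$ is arbitrary.

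We turn to the interior of $U$. The next estimate will take the place of a boundary parametrix.

\begin{lemma}\label{lemma:deform}
Let $F$ be the time-one map of a compactly supported vector field $Y$ on $\R^d$ with Lipschitz constant $\eps\le1$. For all $u\in\FF(\R^d)$,
\[
|\EE_1(u\circ F)-\EE_1(u)|\le C\eps\,\EE_1(u).
\]
\end{lemma}
\pf
It suffices to show that $\EE_1(u\circ F)\le e^{C\eps}\EE_1(u)$, since this can also be applied to $-Y$. By mollification and the lower semicontinuity of $\EE_1$ on $L^2$, we may assume that $Y$ is smooth and that $u\in C_c^\infty(\R^d)$ is real.

In case (B), write $\nu_k$ also for the density. The map $F$ is $e^\eps$-bi-Lipschitz. A change of variables, the monotonicity of $\nu_k$ and \eqref{eqn:moment} give
\[
\EE(u\circ F)\le\frac{e^{2d\eps}}2\int\|\nabla_zu\|^2\nu_k(e^{-\eps}z)\ud z=\frac{e^{3d\eps}}{(2\pi)^d}\int\psi_k(e^\eps\xi)|\widehat u|^2\ud\xi\le e^{C\eps}\EE(u).
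\]
Also $\|u\circ F\|^2\le e^{d\eps}\|u\|^2$.

In case (A), by Gronwall's lemma it suffices to bound the derivative of $\EE_1$ along the flow by $C\eps\EE_1(u)$. This is immediate for $\|u\|^2$ and $a_k\|\nabla u\|^2$. The derivative of $\frac12\|\nabla_zu\|^2$ is
\begin{equation}\label{eqn:derivative}
\la\nabla_z(Y\cdot\nabla u),\nabla_zu\ra=-\tfrac12\la(\operatorname{div}Y)\nabla_zu,\nabla_zu\ra+\la\nabla u(\cdot+z),(\nabla_zY)\nabla_zu\ra.
\end{equation}
The first term on the right is $O(\eps\|\nabla_zu\|^2)$. For the second, let $J$ be the Fourier multiplier $(1+|z|^2|\xi|^2)^{1/2}$. The field $\nabla_zY$ is bounded by $\eps|z|$, and its gradient by $2\eps$. Hence multiplication by $\nabla_zY$ has norm at most $C\eps|z|$ with respect to $\|J^s\cdot\|$ for $s=0$ and $s=1$, and by interpolation for $s=1/2$. Moreover, $\|J^{1/2}\nabla_zu\|\le C|z|\|J^{-1/2}\nabla u\|$. So the second term in \eqref{eqn:derivative} is bounded by
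\[
C\eps|z|^2\|J^{-1/2}\nabla u\|^2\le C\eps\int\big(|z|^2|\xi|^2\wedge|z||\xi|\big)|\widehat u(\xi)|^2\ud\xi.
\]
For $|\xi|\ge1$, \eqref{eqn:moment} gives
\[
\int\big(|z|^2|\xi|^2\wedge|z||\xi|\big)\nu_k(\mathrm dz)=\psi_k(\xi)\int(|z|^2\wedge|z|)\,\nu_{k|\xi|}(\mathrm dz)\le C\psi_k(\xi),
\]
and for $|\xi|\le1$ the left side is at most $C$. Integrating \eqref{eqn:derivative} against $\nu_k$ completes the proof.
\qed

Until the proof of Corollary \ref{cor:Riesz}, we assume the hypotheses of Theorem \ref{thm:main}(ii). By a \emph{symbol} we mean a function $f\in C_c^\infty(D\times\{1/2<|\xi|<2\})$, and $\Op(f)=f(x/k,-i\nabla)$ is its left quantization. We use the standard calculus of these operators and the existence of semiclassical defect measures \cite[Chapters 4 and 5]{Zworski}. Although $\psi_k$ need not be smooth, we have
\begin{equation}\label{eqn:commutator}
\big\|ik[H_0,\Op(f)]-\Op(\alpha|\xi|^{\alpha-2}\xi\cdot\nabla_xf)\big\|\to0,
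\end{equation}
uniformly over bounded sets of symbols. To verify this, write $f$ as a Fourier integral in $x$. Commuting $H_0$ with $e^{i\zeta\cdot x/k}$ produces the multiplier $\psi_k(\xi+\zeta/k)-\psi_k(\xi)$, to which \eqref{eqn:Taylor} and Lemma \ref{lemma:symbol} apply.

\begin{lemma}\label{lemma:propagation}
Let $K\subset D\times\Sph$ be compact, and suppose that all trajectories starting in $K$ are regular on $[-M,M]$. Let $S_k:L^2(\R^d)\to L^2(U)$ satisfy
\[
\|S_k\|\le1,\qquad\|S_k\|_\HS+k\|(H-1)S_k\|_\HS\le Ck^{(d-1)/2},
\]
and $\|\Op(f)S_k\|_\HS=o(k^{(d-1)/2})$ for every symbol $f$ vanishing near $K$. If $|t|\le M$ and $\Phi^t(K)\cap K=\emptyset$, then
\[
\Tr\big(S_k^*e^{-itkH/\alpha}S_k\big)=o(k^{d-1}).
\]
\end{lemma}
\pf
Let $u=u_k(t)=k^{(1-d)/2}e^{-itk(H-1)/\alpha}S_k$. Applying $u$ to an orthonormal basis, we view it as an $\ell^2$-valued function on $\R^d$. Norms and forms are summed over the components. Then $\|u\|\le C$ and $\|(H-1)u\|\le C/k$, uniformly in $t$. We must show that $\la u_k(t),u_k(0)\ra\to0$, and we are free to pass to subsequences. Write $\QQ(g,g')=\EE(g,g')-\la g,g'\ra$.

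\emph{Step 1: localization.} We have $\|\one_{\{\delta\le\eps k\}}u\|\le k^{(1-d)/2}\|\one_{\{\delta\le\eps k\}}\Pi_b\|_\HS+C/b$. So \eqref{eqn:nonconcentration} gives
\begin{equation}\label{eqn:tight}
\lim_{\eps\to0}\limsup_{k\to\infty}\sup_t\|\one_{\{\delta\le\eps k\}}u_k(t)\|=0.
\end{equation}
Take $\chi\in C_c^\infty(D)$ with $0\le\chi\le1$ and $\chi=1$ on $\{\delta_D\ge\eps\}$, and let it act as multiplication by $\chi(x/k)$. For $\phi=\chi$ or $\phi=1-\chi^2$, the identity
\[
\nabla_z(\phi u)\nabla_z\bar g-\nabla_zu\,\nabla_z(\phi\bar g)=(\nabla_z\phi)(u\nabla_z\bar g-\bar g\nabla_zu)
\]
and its analogue for $\nabla$ imply that
\begin{equation}\label{eqn:local}
|\QQ(\phi u,g)-\QQ(u,\phi g)|\le C_\chi\psi(k)^{-1/2}\EE_1(u)^{1/2}\EE_1(g)^{1/2},\qquad g\in\FF(\R^d).
\end{equation}
Here we used that $a_kk^{-2}+\int(|z|^2k^{-2}\wedge1)\nu_k(\mathrm dz)=C/\psi(k)$. If $\phi g\in\FF(U)$, then $\QQ(u,\phi g)=\la(H-1)u,\phi g\ra=O(\|g\|/k)$. The choice $\phi=1-\chi^2$ and $g=\phi u$ in \eqref{eqn:local} thus gives $\EE_1(\phi u)=2\|\phi u\|^2+o(1)$. The choice $\phi=\chi$ with arbitrary $g$ gives
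\begin{equation}\label{eqn:elliptic}
\|(1+H_0)^{-1/2}(H_0-1)\chi u\|\to0.
\end{equation}
Let $q\in C_c^\infty(\{1/2<|\xi|<2\})$ equal $1$ near $\Sph$, and put $v=\chi\,q(-i\nabla)\chi u$. On the support of $1-q$ we have $|\psi_k-1|\ge c(1+\psi_k)$. Since $u-v=(1-\chi^2)u+\chi(1-q(-i\nabla))\chi u$, it follows from \eqref{eqn:tight}, \eqref{eqn:elliptic} and \eqref{eqn:commutator} that
\begin{equation}\label{eqn:approx}
\lim_{\eps\to0}\limsup_{k\to\infty}\sup_t\EE_1(u-v)=0,\qquad\lim_{k\to\infty}\sup_t\|(H_0-1)v\|=0.
\end{equation}

Let $f$ be a symbol, and suppose that $\chi=1$ near its spatial support. Then $\Op(f)\chi$ differs from $\Op(f)$ by a smoothing operator of norm $O(k^{-\infty})$. Both $\Op(f)\chi$ and its adjoint map into $C_c^\infty(U)$. Hence \eqref{eqn:restrict} and \eqref{eqn:commutator} show that $\la\Op(f)\chi u,u\ra$ is Lipschitz in $t$, uniformly in $k$. Along a subsequence, there are therefore positive measures $\mu_t$ with
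\[
\la\Op(f)u_k(t),u_k(t)\ra\to\mu_t(f)\quad\text{for all $t$ and all symbols }f.
\]
By \eqref{eqn:approx}, $\mu_t$ is carried by $D\times\Sph$, and its mass is $\lim\|u_k(t)\|^2$, which does not depend on $t$. We may assume that this mass is positive.

\emph{Step 2: conservation of tangential momentum.} Call a vector field $Y$ on $\R^d$ \emph{admissible} if it is Lipschitz, compactly supported and smooth in $D$, is tangent to $\partial D$ at the $C^{1,1}$ points, and vanishes at the other boundary points. We claim that $f_Y(x,\omega)=e^{iY(x)\cdot\omega}$ then satisfies the transport identity with no boundary term:
\begin{equation}\label{eqn:transport}
\mu_t(f_Y)-\mu_0(f_Y)=\int_0^t\mu_s(\omega\cdot\nabla_xf_Y)\ud s.
\end{equation}
Let $F_k$ be the time-one map of $Y(\cdot/k)$, and let $\TT g=g\circ F_k$. By uniqueness for ordinary differential equations, the flow preserves $\partial U$, and hence $U$. So $\TT$ and $\TT^{-1}$ preserve $\FF(U)$. Also $\|\TT^*-\TT^{-1}\|\le C/k$. By Lemma \ref{lemma:deform} and polarization, the form
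\[
\mathcal B(g,g')=k\big(\QQ(\TT g,g')-\QQ(g,\TT^{-1}g')\big)
\]
satisfies $|\mathcal B(g,g')|\le C\EE_1(g)^{1/2}\EE_1(g')^{1/2}$. Since $\|(H-1)u\|\le C/k$,
\begin{equation}\label{eqn:Heisenberg}
\frac{\mathrm d}{\mathrm dt}\la\TT u,u\ra=\frac{ik}\alpha\big(\la\TT u,(H-1)u\ra-\la(H-1)u,\TT^*u\ra\big)=\frac i\alpha\mathcal B(u,u)+O(1/k).
\end{equation}
By \eqref{eqn:approx}, replacing $u$ with $v$ in $\la\TT u,u\ra$ and $\mathcal B(u,u)$ causes errors that vanish when $k\to\infty$ and then $\eps\to0$.

For $v$, the calculation takes place inside $U$. Let $\widetilde\chi(x)\widetilde q(\xi)$ be a symbol equal to $1$ near the support of $\chi(x)q(\xi)$. Then $\widetilde\chi\TT\widetilde q(-i\nabla)=\Op(f_k)$, where
\[
f_k(x,\xi)=\widetilde\chi(x)\widetilde q(\xi)e^{i\xi\cdot(F_k(kx)-kx)}\to\widetilde\chi(x)\widetilde q(\xi)e^{iY(x)\cdot\xi}\quad\text{in }C_c^\infty.
\]
The function $(1-\widetilde q(-i\nabla))v$ is $O(k^{-\infty})$ in every Sobolev norm. Hence $\la\TT v,v\ra\to\mu_t(\chi^4f_Y)$. Likewise, by \eqref{eqn:commutator} and \eqref{eqn:approx},
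\[
\frac i\alpha\mathcal B(v,v)=\frac{ik}\alpha\la[H_0,\Op(f_k)]v,v\ra+O(\|(H_0-1)v\|)+o(1)\to\mu_t(\chi^4\,\omega\cdot\nabla_xf_Y).
\]
Integrate \eqref{eqn:Heisenberg} in time, let $k\to\infty$, and then let $\eps\to0$. Since $\nabla Y$ is bounded, this proves \eqref{eqn:transport}.

\emph{Step 3: reflection.} There are finitely many admissible fields $Y_i$ that span $\R^d$ at each point of $D$ and span the tangent space at each $C^{1,1}$ point. For the first property, multiply the coordinate vectors $e_i$ by a regularized distance to $D^c$. For the second, consider the boundary fields $\sum_nc_n\zeta_n(e_i-(e_i\cdot\mathbf n)\mathbf n)$. Here the $\zeta_n\ge0$ are smooth, are supported in $C^{1,1}$ charts, and have no common zero among the $C^{1,1}$ points, and the $c_n>0$ are so small that the sums are Lipschitz. Whitney's theorem extends these fields to admissible ones. See \cite[Chapter VI, Section 2]{Stein} for both constructions.

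Define a continuous map on $\overline D\times\Sph$ by
\[
\Psi(x,\omega)=\big(Y_i(x)\cdot\omega,\ x_l\,Y_i(x)\cdot\omega\big)_{i,l}.
\]
It does not vanish when $x\in D$. Wherever $\Psi\ne0$, the point $x$ is recovered from $\Psi$ by taking ratios. When $x\in D$, the vector $\omega$ is also a smooth function of $\Psi$. Define a bounded Borel vector field $V$ by $V\circ\Psi=\omega\cdot\nabla_x\Psi$ on $D\times\Sph$, and $V=0$ off the image of this set. All linear combinations of the fields $Y_i$ and $x_lY_i$ are admissible. So \eqref{eqn:transport} is the Fourier transform of the continuity equation for the image measures $\Psi_*\mu_t$ and the field $V$. After normalization, the superposition principle represents these measures, for $|t|\le M$, by a random integral curve $y(t)$ of $V$. Almost surely $y(0)\in\Psi(K)$, and $y(t)\in\Psi(D\times\Sph)$ for almost every $t$. By continuity, $y(t)\in\Psi(\overline D\times\Sph)$ for every $t$.

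We claim that every such curve is the image of a billiard trajectory. On any time interval on which $y(t)=\Psi(x(t),\omega(t))$ with $x(t)\in D$, we have $x'=\omega$ and $\omega'=0$. So the claim holds up to the first reflection time $t_1>0$. Let $\omega_-$ and $\omega_+$ be the incoming and reflected directions. The reflection is not perpendicular, so $y(t_1)\ne0$, and $x(t)$ is well defined and continuous near $t_1$. Let $t>t_1$ be close to $t_1$, with $x(t)\in D$. By the continuity of $y$, the tangential part of $\omega(t)$ is close to that of $\omega_-$. Hence $\omega(t)$ is close to $\omega_-$ or to $\omega_+$.

In the first case, by transversality, the curve could be followed backward inside $D$ for a time independent of $t$. This contradicts $x(t_1)\in\partial D$. In the second case, it moves forward along a straight segment in $D$ for a time independent of $t$. Such times $t$ accumulate at $t_1$, so the curve continues as the reflected ray. Induction over the reflections, and the same argument for negative times, prove the claim. Thus $\mu_t$ is carried by $\Phi^t(K)$.

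Suppose finally that $\Phi^t(K)\cap K=\emptyset$, so that $\mu_t(K)=0$. Take a symbol $0\le f\le1$ that equals $1$ near $K$. Since $\mu_0$ is carried by $K$ and no mass is lost, $\|(1-\Op(f))u_k(0)\|\to0$. Therefore
\[
\limsup_{k\to\infty}|\la u_k(t),u_k(0)\ra|\le C\limsup_{k\to\infty}\|\Op(f)^*u_k(t)\|=C\mu_t(f^2)^{1/2},
\]
and the right side can be made arbitrarily small.
\qed

The last lemma is the only place where non-periodicity is used.

\begin{lemma}\label{lemma:inside}
Let $\Lambda=1$ and $0<\eps<1$. If $r=r_k\in[\eps k/2,\eps k]$, then $\int_U\sigma_r^2e\ud x=o(k^{d-1})$.
\end{lemma}
\pf
Fix $M,b\ge1$ and let $t_0=\alpha\eps/12$. Choose a compact set $\mathcal G\subset D\times\Sph$, whose complement has measure at most $1/M$, such that the trajectories starting in $\mathcal G$ are regular at all times and not periodic. The billiard flow is continuous near regular trajectories. By compactness, there is therefore $0<\varrho<t_0/4$ with the following property. If $K$ is compact, meets $\mathcal G$ and has diameter at most $3\varrho$, then all trajectories from $K$ are regular on $[-M,M]$, and $\Phi^t(K)\cap K=\emptyset$ for $t_0\le|t|\le M$.

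Take $\rho=\varrho k$ and $w=b/k$. Decompose $\sigma_r^2=\sum_j\chi_j^2$, where $\chi_j=\sigma_r\chi_*((\cdot-x_j)/\rho)$ as in Lemma \ref{lemma:middle}. The non-zero $\chi_j$ are cutoffs of size $\rho$, and $\eps k/4$ is a free length for them in every direction. By \eqref{eqn:off}, the frequencies with $||\xi|-1|>w$ contribute at most
\[
Ck^{d-1}/(\varrho^2b)+o(k^{d-1})
\]
to the sum over $j$ of \eqref{eqn:resolution}. To treat the other frequencies, partition $\Sph$ into finitely many Borel sets $\Omega$ of diameter at most $\varrho$, and consider the cells $K=\overline{B(x_j/k,\varrho)}\times\overline\Omega$. By \eqref{eqn:on}, the cells that miss $\mathcal G$ contribute at most $Ck^{d-1}/(\eps M)+o(k^{d-1})$ in total.

For a cell that meets $\mathcal G$, let $\Xi=\{s\omega:|s-1|\le w,\ \omega\in\Omega\}$ and $S_k=\chi_j\one_\Xi(-i\nabla)$. For any bounded operator $A$,
\[
\Tr(S_k^*AS_k)=(2\pi)^{-d}\int_\Xi\la A\varphi_\xi,\varphi_\xi\ra\ud\xi.
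\]
By \eqref{eqn:quasimode} and the symbol calculus, $S_k$ satisfies the hypotheses of Lemma \ref{lemma:propagation}. Apply \eqref{eqn:Esseen} with $T=Mk/\alpha$ to the measures $J\mapsto\Tr(S_k^*\one_J(H)S_k)$ and $J\mapsto\Tr(S_k^*\one_J(H_0)S_k)$. In this case
\[
Z(t)=\Tr(S_k^*e^{-itH}S_k)-\Tr(S_k^*e^{-itH_0}S_k).
\]
By \eqref{eqn:Z}, the integral of $|Z(t)/t|$ over $|t|\le t_0k/\alpha$ is $O(k^{d-\beta})$. For $t_0\le|s|\le M$, both traces in $Z(sk/\alpha)$ are $O(k^{d-1})$ uniformly in $s$, and $o(k^{d-1})$ for each $s$. For the first trace, this is Lemma \ref{lemma:propagation}. For the second, it follows from \eqref{eqn:free}, because the packet has moved by more than its diameter. By dominated convergence, the first term on the right of \eqref{eqn:Esseen} is $o(k^{d-1})$. By \eqref{eqn:Lorentz}, the second term is at most $C|\Omega|\rho^d/(Mk)+o(k^{d-1})$.

Summing over the finitely many cells, we get
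\[
\limsup_{k\to\infty}k^{1-d}\Big|\int_U\sigma_r^2e\ud x\Big|\le\frac C{\varrho^2b}+\frac C{\eps M},
\]
where $C$ does not depend on $b$, $\varrho$ or $M$. Let $b\to\infty$ and then $M\to\infty$.
\qed

All three zones are now under control.\bigskip

\noindent\textbf{Derivation of the second term in Theorem \ref{thm:main}.}
Take $\Lambda=1$, and fix $R\ge1$ and $\eps\in(0,1)$. Choose $r=2^nR\in(\eps k/2,\eps k]$, and write $1=\kappa_R^2+(\sigma_R^2-\sigma_r^2)+\sigma_r^2$. Applying Lemmas \ref{lemma:layer}, \ref{lemma:middle} and \ref{lemma:inside} to the three terms and letting $\eps\to0$, we find that
\[
\limsup_{k\to\infty}\Big|k^{1-d}\int_Ue\ud x-|\partial D|\,I(R)\Big|\le CR^{-\theta}.
\]
This holds for every $R\ge1$. Hence $I(\infty)=\lim_{R\to\infty}I(R)$ exists, and $k^{1-d}\int_Ue\to|\partial D|\,I(\infty)$.

In view of \eqref{eqn:goal}, it remains to show that $I(\infty)=-c_\alpha$. By the spectral theorem and scaling,
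\[
p_\HH^{(\alpha)}(1,se_d,se_d)-p^{(\alpha)}(1,0)=\int_0^\infty e^{-y}y^{d/\alpha}e_\HH(y^{1/\alpha}s)\ud y.
\]
Multiply by $\cos^2\vartheta(s/R)$ and integrate over $s>0$. The right side becomes
\[
\int_0^\infty e^{-y}y^{(d-1)/\alpha}I(Ry^{1/\alpha})\ud y.
\]
The function $I$ is bounded, so letting $R\to\infty$ gives $-B_\alpha=\Gamma(1+(d-1)/\alpha)I(\infty)$. By \eqref{eqn:constant}, the proof is complete.
\qed

\noindent\textbf{Derivation of Corollary \ref{cor:Riesz}.}
For $y>0$, let
\[
E_k(y)=k^{1-d}\big(N_D(y\psi(k))-(2\pi)^{-d}|D|\,|\{\psi\le y\psi(k)\}|\big).
\]
By Theorem \ref{thm:main}(i) and Lemma \ref{lemma:symbol}, $|E_k(y)|\le C(1+y)^{2d/\alpha}$. For $t>0$,
\[
t\int_0^\infty e^{-ty}E_k(y)\ud y=k^{1-d}\int_U\big(p_U(t,x,x)-p(t,0)\big)\ud x.
\]
On the right, insert $1=\kappa_R^2+\sigma_R^2$. The second part is $O(R^{1-\beta})$ by Lemma \ref{lemma:HS}. The first part is evaluated by \eqref{eqn:kernel} and the last paragraph of the proof of Lemma \ref{lemma:layer}. Letting $k\to\infty$ and then $R\to\infty$ shows that the right side tends to $-B_\alpha|\partial D|t^{-(d-1)/\alpha}$. By weak-$*$ compactness and the uniqueness of Laplace transforms,
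\[
E_k(y)\to-c_\alpha|\partial D|\,y^{(d-1)/\alpha}\quad\text{weakly-$*$ in }L^\infty(0,2).
\]
In case (A), restoring the long jumps changes $E_k$ by $o(1)$ and by an affine change of variable that tends to the identity. So this limit also holds for the original process. Testing it against $\gamma(1-y)^{\gamma-1}\one_{(0,1)}(y)$, with $k=\psi^{-1}(\lambda)$, gives the corollary.
\qed

\section{Examples}\label{section:examples}

We list some sets and processes to which Theorem \ref{thm:main}(ii) applies.

\begin{example}[Non-periodic Sets]\label{example:sets}
\begin{em}
Every polytope with Lipschitz boundary, convex or not, is non-periodic. Indeed, unfolding a periodic trajectory of length $T$ produces a product $g$ of reflections in faces, with linear part $g_0$, such that $g_0\omega=\omega$ and $g(x)=x+T\omega$. If $g_0$ is not the identity, then $\omega$ lies in a proper subspace. Otherwise $\omega$ is determined by $g$. There are only countably many such products $g$. Convex sets with analytic boundary \cite[Section 1.3]{SV} and generic smooth domains \cite{PSt} are also non-periodic.
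\end{em}
\end{example}

\begin{example}[Stable and Relativistic Processes]
\begin{em}
Let $D$ be as in Example \ref{example:sets}. For $\psi(\xi)=|\xi|^\alpha$ with $\alpha\in(0,2)$,
\[
N_D(\lambda)=W_d|D|\lambda^{d/\alpha}-c_\alpha|\partial D|\lambda^{(d-1)/\alpha}+o(\lambda^{(d-1)/\alpha}).
\]
For $\psi(\xi)=\sqrt{|\xi|^2+m^2}-m$, we have $\psi^{-1}(\lambda)=\lambda+m+o(1)$. In $\R^3$, the mass therefore enters at the same order as the boundary:
\[
N_D(\lambda)=\frac{|D|}{6\pi^2}\lambda^3+\Big(\frac{m|D|}{2\pi^2}-c_1|\partial D|\Big)\lambda^2+o(\lambda^2).
\]
More generally, the theorem covers every subordinate Brownian motion whose exponent is regularly varying with positive index, as well as its truncations.
\end{em}
\end{example}

\begin{example}[Jump Diffusion]
\begin{em}
If $a>0$, then $\psi\in\RR_2(\infty)$ for every isotropic L\'evy measure. For instance, when $\psi(\xi)=|\xi|^2+|\xi|$ and $D$ is a planar set as in Example \ref{example:sets},
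\[
N_D(\lambda)=\frac{|D|}{4\pi}\lambda-\frac{|D|+|\partial D|}{4\pi}\sqrt\lambda+o(\sqrt\lambda).
\]
\end{em}
\end{example}

\begin{example}[Singular L\'evy Measure]
\begin{em}
Let $\alpha\in(1,2)$ and $a=0$. Let $\nu$ spread the mass $n^{\alpha-1}$ uniformly over the sphere of radius $1/n$, for each integer $n\ge1$. Then $\nu(|z|>r)\sim r^{-\alpha}/\alpha$ as $r\to0$, so $\psi\in\RR_\alpha(\infty)$. This process has no jump density, yet its boundary coefficient is that of the $\alpha$-stable process.
\end{em}
\end{example}

\end{document}
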